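\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{THM}{Theorem}

\def\F{{\mathbb{F}}}
\def\bF{{\overline{\mathbb{F}}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\cI{{\mathcal{I}}}
\def\cU{{\mathcal{U}}}
\def\cV{{\mathcal{V}}}
\def\cP{{\mathcal{P}}}
\def\cB{{\mathcal{B}}}
\def\cD{{\mathcal{D}}}
\def\rank{\mathrm{rank}}
\def\NG{\mathrm{NG}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Lower Bounds for Algebraic Subspace Evasive Sets\\ and Tur\'an Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A subset of $\F_q^n$ with boundedly many points in each $k$-dimensional affine subspace has size $O(q^{n-k})$. Dvir and Lovett reached this size using everywhere-finite varieties, at the price of an intersection bound exponential in $k$. We show that this price is necessary. In large characteristic, every such variety has $2^m$ rational points in some $k$-dimensional affine subspace, where $m=\min(k,n-k)$. More generally, \emph{every} set of this size that is defined by polynomials of bounded degree has $2^{\sqrt m-1/2}$ points in one. The same method applies to the Zarankiewicz problem. An algebraic graph on $\Theta(q^s)$ vertices with $\Omega(q^{2s-1})$ edges, in which any $s$ vertices have a zero-dimensional common neighborhood, contains $K_{s,2^{s-2}}$. So the exponential dependence on $s$ in Bukh's construction cannot be avoided by graphs of this kind, and no such graph is $K_{s,s}$-free for $s\ge4$. Finally, we show that in large characteristic the projective norm graph contains $K_{s,(s-1)!}$, which matches the upper bound of Alon, R\'onyai and Szab\'o.
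\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Evasive sets of maximum size}

We call a $k$-dimensional affine subspace a \emph{$k$-flat}. A set $S\subset\F_q^n$ is \emph{$(k,c)$-subspace evasive} if no $k$-flat contains more than $c$ of its points. Cutting the space into parallel flats gives $|S|\le c\,q^{n-k}$. Dvir and Lovett \cite{DL12} attained this order of magnitude with $c=n^k$. Their sets are the rational points of \emph{everywhere-finite} varieties: varieties of codimension $k$ that meet each $k$-flat in finitely many points, even over the algebraic closure. Products of these gave sets of size $q^{(1-\eps)n}$ with $c=(k/\eps)^k$.

The exponential in these bounds comes from Bezout's theorem, and one would like to know whether it is really there. For sets of size $q^{(1-\eps)n}$ it is not. Random sets have $c=O(k/\eps)$, and after an improvement by Ben-Aroya and Shinkar \cite{BS14}, Brakensiek et al.\ \cite{BCC26} came within a logarithmic factor of this explicitly, for constant $k$ and $\eps$. The smallest $c$ for sets of size $\Omega(q^{n-k})$, a question raised by Sudakov and Tomon \cite{ST24}, is much less understood. Random sets of this size have unbounded intersections as $q\to\infty$, and every construction that we know of is algebraic. Lim, Nie and Zeng \cite{LNZ25} obtained $c=O_k(n^{1+1/2+\cdots+1/k})$ and showed that their varieties have asymptotically the least degree among everywhere-finite complete intersections, for fixed $k$. We know of no earlier lower bound on $c$ that is superpolynomial in $k$, even for algebraic sets.

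We prove such a bound. Say that a variety in $\bF_q^N$ has \emph{complexity at most $M$} if $N\le M$ and it is the zero set of at most $M$ polynomials over $\F_q$, each of degree at most $M$. It need not be irreducible. A set $S\subset\F_q^n$ has complexity at most $M$ if it is the projection, to the first $n$ coordinates, of the $\F_q$-points of such a variety. By adding variables one can express inequations and images of polynomial maps in this way, and indeed any fixed first-order formula \cite{CDM92}.

\begin{THM}[Main theorem]\label{THM-main}
For every $M$ there is a constant $C$ with the following property. Let $\F_q$ have characteristic at least $C$, let $1\le k<n$, and put $m=\min(k,n-k)$. If $S\subset\F_q^n$ has complexity at most $M$ and $|S|\ge C q^{n-k-1}$, then some $k$-flat contains at least $2^{\sqrt m-1/2}$ points of $S$.
\end{THM}

The bound does not depend on $M$, so raising the degrees or adding variables cannot help. When the intersections with flats have small dimension, the bound becomes exponential.

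\begin{THM}\label{THM-finite}
In the setting of Theorem~\ref{THM-main}, suppose also that $S$ lies in a variety $V\subset\bF_q^n$ of complexity at most $M$ which meets every $k$-flat defined over $\F_q$ in dimension at most $e$, where $e\ge0$. Then some $k$-flat contains at least $2^{m-e}$ points of $S$. In particular, if $V$ is everywhere-finite then some $k$-flat contains $2^m$ points of $S$.
\end{THM}

Theorem~\ref{THM-finite} is tight up to the base of the exponent when $n=2k$. The proof in \cite{LNZ25} yields an everywhere-finite complete intersection of degrees $d_1,\ldots,d_k$ whenever $\binom{d_i+i}{i}>(k+1)(n-k)$ for all $i$. For $n=2k$ all but $O(k^{2/3})$ of the degrees can be $3$, which gives $c=3^{k+o(k)}$.

The hypothesis on $|S|$ is also tight, up to the constant $C$. Let $n\ge k+2$ and $c=(k+1)(n-k)$, and let $S$ be the zero set of $k+1$ random polynomials of degree at most $c$. Their values at any $c+1$ points are independent, so a given flat contains $c+1$ points of $S$ with probability at most $q^{-c-1}$. There are $O(q^c)$ flats. Hence, with high probability, $S$ is $(k,c)$-subspace evasive and has size at least $q^{n-k-1}/2$. Thus for algebraic sets in $\F_q^{2k}$ the best $c$ jumps from $O(k^2)$ to at least $2^{\Omega(\sqrt k)}$ in the last factor of $q$.

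\subsection{Graphs without $K_{s,t}$}

K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54} proved that a $K_{s,t}$-free graph on $N$ vertices has $O(N^{2-1/s})$ edges. A well-known conjecture says that this is tight for all $t\ge s$. The conjecture is known for $s\le 3$ \cite{ERS66,Brown66}, for $t>(s-1)!$ by the norm graphs \cite{KRS96,ARS99}, and for $t\ge9^{s+o(s)}$ by a theorem of Bukh \cite{Bukh24}. The constructions for general $s$ share one pattern. The vertices are points of $s$-dimensional varieties and the edges are points of a hypersurface in their product. One shows that any $s$ vertices have a zero-dimensional common neighborhood, and then counts its points by Bezout's theorem.

Blagojevi\'c, Bukh and Karasev \cite{BBK13} gave the first obstruction to this pattern, and theirs is the closest earlier work to ours. They used equivariant topology to find grids in real hypersurfaces, and deduced that the constructions for $s=2,3$ have no analogue for $s\ge4$. To our knowledge, the grids known to exist had size polynomial in $s$. We find exponentially large ones, over the finite field itself.

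\begin{THM}\label{THM-graphs}
For all $s\ge2$ and $M$ there is a constant $C$ with the following property. Let $\F_q$ have characteristic at least $C$. Let $X,Y$ be varieties of dimension at most $s$ and let $Z=Z_1\setminus Z_2\subset X\times Y$, where $X,Y,Z_1,Z_2$ have complexity at most $M$. Let $G$ be the bipartite graph with sides $X(\F_q),Y(\F_q)$ and edge set $Z(\F_q)$. Suppose that $G$ has at least $Cq^{2s-2}$ edges, and that for all distinct $x_1,\ldots,x_s\in X(\F_q)$,
\[
\dim\{y\in Y(\bF_q):(x_i,y)\in Z\text{ for all }i\}\le e ,
\]
where $0\le e\le s-2$. Then some $s$ vertices in $X(\F_q)$ have $2^{s-2-e}$ common neighbors in $G$.
\end{THM}

For $e=0$ the theorem is sharp when $s=2$ and $s=3$, and for every $s\ge4$ it produces a $K_{s,s}$. For large $s$ it matches Bukh's bound up to the base of the exponent.

For a specific graph the method can give the exact answer. The \emph{projective norm graph} $\NG(q,s)$ has vertex set $\F_{q^{s-1}}\times\F_q^*$. Two distinct vertices $(A,a)$ and $(B,b)$ are adjacent if the norm of $A+B$ equals $ab$. Alon, R\'onyai and Szab\'o \cite{ARS99} proved that any $s$ vertices have at most $(s-1)!$ common neighbors. Bayer, M\'esz\'aros, R\'onyai and Szab\'o \cite{BMRS19} ask for the true maximum, since a smaller value would improve the known range of the conjecture. Extending work of Grosu \cite{Grosu18}, they show that it is $6$ for $s=4$ in characteristic at least $5$. For general $s$ they record only the lower bound $s-1$. We answer their question in large characteristic.

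\begin{THM}\label{THM-norm}
For every $s\ge2$ there is a constant $C$ such that $\NG(q,s)$ contains $K_{s,(s-1)!}$ whenever $\F_q$ has characteristic at least $C$.
\end{THM}

\subsection{The method}

A flat tangent to a variety meets it in the zero set of $m$ functions that vanish to second order. If the point of tangency is isolated, its multiplicity is at least $2^m$. Our first ingredient (Theorem~\ref{thm-split}) turns multiplicity into rational points: a solution of multiplicity $\mu$ can be split into $\mu$ distinct solutions, all defined over the ground field.

If the point of tangency is not isolated, the flat need not contain any other rational point. For example, a tangent plane meets an elliptic quadric in two conjugate lines. The second ingredient handles this. Suppose that tangent flats meet the variety in codimension $j$. Moving inside such an intersection changes the tangent space by a matrix of rank at most $j$. After at most $j+1$ moves, the points reached form a subvariety that does not depend on any choice of conjugates, and so is defined over the ground field. If $j(j+1)<m$, this subvariety has infinitely many rational points in some flat.

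Several ideas here are borrowed. That points of large corank force exponential multiplicity was observed by Lazarsfeld for generic projections (see \cite{BE10}). Showing that a monodromy group is symmetric by finding transpositions is classical \cite{Harris79}. Chains of subvarieties that stabilize are a standard tool of Campana and of Koll\'ar, Miyaoka and Mori (see \cite[IV.4]{Kollar96}). Claim~\ref{cla-levi} is the usual foliation by the kernel of the Levi form \cite{Freeman74}. The passage between finite fields and characteristic zero is due to Ax \cite{Ax68}.

\subsection{What is not proved}

We do not improve any explicit construction, and we do not disprove the conjecture on $K_{s,t}$-free graphs. Our results say nothing about sets of unbounded complexity or about small characteristic. We do not know whether $\sqrt m$ can be replaced by $\Omega(m)$ in Theorem~\ref{THM-main}. For graphs we treat only edge sets of codimension one, and we have not removed the hypothesis on $e$. What Theorem~\ref{THM-graphs} shows is that such a graph with subexponential $t$ must have $s$ vertices whose common neighborhood has dimension $(1-o(1))s$ and yet has fewer than $t$ rational points.

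\subsection{Organization}

Section~\ref{sec-split} proves the splitting theorem over a pseudo-algebraically closed subfield of $\C$. Over the same field, Section~\ref{sec-evasive} treats evasive sets and Section~\ref{sec-graphs} treats graphs. Section~\ref{sec-transfer} returns to finite fields and derives Theorems~\ref{THM-main}--\ref{THM-norm}. The facts on ultraproducts that it uses are listed in Appendix~\ref{sec-ultra}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Splitting a multiple solution}\label{sec-split}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $F$ be a subfield of $\C$. An \emph{$F$-variety} is a non-empty, Zariski locally closed subset of some $\C^N$ that is defined over $F$ and is irreducible over $\C$. In Sections~\ref{sec-split}--\ref{sec-graphs} we assume that $F$ is \emph{pseudo-algebraically closed}, meaning that every $F$-variety has an $F$-point. We use two facts repeatedly.
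\begin{enumerate}
\item[(F1)] The $F$-points of an $F$-variety are Zariski dense in it.
\item[(F2)] Let $V$ be locally closed and defined over $F$. If an $F$-point of $V$ lies on only one irreducible component, for instance because it is a smooth point, then that component is an $F$-variety.
\end{enumerate}
For (F1), the closure of the $F$-points is defined over $F$, so its complement is empty or an $F$-variety without $F$-points. For (F2), the Galois group permutes the components and fixes the point. The words `open', `closed' and `dense' refer to the Zariski topology, while `near' and `neighborhood' refer to the Euclidean one.

\begin{define}[Non-degenerate equation]\label{def-nondeg}
Let $T$ and $Y$ be smooth $F$-varieties with $\dim Y=s$. Let $f(t,y)$ be a regular function, defined over $F$, on an open subset of $T\times Y$. We say that $f$ is \emph{non-degenerate} at one of its zeros if, in local coordinates, the $(1+s)\times(1+\dim T)$ matrix
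\begin{equation}\label{eq-bordered}
\begin{pmatrix} 0&\partial_t f\\ \partial_y f&\partial_t\partial_y f\end{pmatrix}
\end{equation}
has rank $s+1$ there.
\end{define}

Changing coordinates on $T$ or on $Y$, or multiplying $f$ by a holomorphic unit, changes \eqref{eq-bordered} by row and column operations. So the definition does not depend on these choices.

Consider $s$ equations $f_i(t_i,y)=0$, where $y\in Y$ and each $t_i$ ranges over its own parameter space $T_i$. Write $T=T_1\times\cdots\times T_s$ and $t=(t_1,\ldots,t_s)$, and let $D(t,y)$ be the $s\times s$ matrix with rows $\partial_yf_i$. A solution $y$ is \emph{simple} if $D(t,y)$ is invertible. The \emph{multiplicity} of an isolated solution $y$ is the dimension of the quotient of the local ring of $Y$ at $y$ by the functions $f_i(t_i,\cdot)$.

\begin{thm}[Splitting]\label{thm-split}
Let $t^0\in T(F)$ and $y^0\in Y(F)$. Suppose that each $f_i$ vanishes and is non-degenerate at $(t_i^0,y^0)$, and that $y^0$ is an isolated solution of multiplicity $\mu$ for the parameter $t^0$. Then there is an $F$-variety $K\subset T\times Y^\mu$ such that:
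\begin{enumerate}
\item For each $(t,y_1,\ldots,y_\mu)\in K$, the points $y_1,\ldots,y_\mu$ are distinct simple solutions for the parameter $t$.
\item $K$ has points arbitrarily near $(t^0,y^0,\ldots,y^0)$.
\end{enumerate}
\end{thm}

By (F1), $K$ has an $F$-point. We may also ask this $F$-point to satisfy any open condition that holds at the points of $K$ near $(t^0,y^0,\ldots,y^0)$. Multiplicities will be bounded using the following standard fact.

\begin{lem}\label{lem-corank}
If $y^0$ is an isolated solution and $D(t^0,y^0)$ has rank at most $s-r$, then the multiplicity of $y^0$ is at least $2^r$.
\end{lem}

\begin{proof}
After an invertible linear change of the equations, $r$ of them vanish to order at least two at $y^0$. The multiplicity is at least the product of the orders of vanishing \cite[Corollary 12.4]{Fulton}.
\end{proof}

We turn to the proof of Theorem~\ref{thm-split}. Let $\cI\subset T\times Y$ be the set of all solutions $(t,y)$, let $\phi:\cI\to T$ be the projection, and let $w=(t^0,y^0)$. Non-degeneracy implies $\partial_tf_i\ne0$ at $w$. Near $w$ we can therefore solve the $i$-th equation for one coordinate of $t_i$. This shows that $\cI$ is smooth at $w$ of dimension $\dim T$, and that the Jacobian determinant of $\phi$ is a unit times $\det D$.

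The point $w$ is isolated in its fiber. By the local theory of finite holomorphic maps \cite[Chapter 5.2]{GH}, there are an arbitrarily small connected neighborhood $\cU$ of $w$ in $\cI$ and a ball $\cV$ around $t^0$ such that $\phi:\cU\to\cV$ is a proper $\mu$-sheeted branched covering, in which $w$ is the only point over $t^0$. The first two claims hold once $\cU$ is small enough.

\begin{claim}\label{cla-reduced}
The function $\det D$ vanishes to order exactly one along each component of its zero set in $\cU$.
\end{claim}

\begin{proof}
The columns of \eqref{eq-bordered} are the partial derivatives of the map
\[
(\lambda_i,t_i)\mapsto\lambda_i\cdot\big(f_i(t_i,y^0),\,\partial_yf_i(t_i,y^0)\big)\in\C^{1+s}
\]
at $(1,t_i^0)$, so this map is a submersion there. Hence $\lambda_i\partial_yf_i$ remains a submersion to $\C^s$ on the set where $f_i(t_i,y^0)=0$. The rows of $D$ have separate parameters. It follows that
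\[
(\lambda,t,y)\mapsto\mathrm{diag}(\lambda)\,D(t,y)
\]
is a submersion from $(\C^*)^s\times\cI$ to the space of $s\times s$ matrices, near $((1,\ldots,1),w)$. The determinant is a reduced function on that space, and so its pullback $\lambda_1\cdots\lambda_s\det D$ is reduced.
\end{proof}

\begin{claim}\label{cla-separate}
Let $(t,y),(t,y')\in\cU$. If the vectors $\partial_tf_i(t_i,y)$ and $\partial_tf_i(t_i,y')$ are proportional for some $i$, then $y=y'$.
\end{claim}

\begin{proof}
Consider the map $(t_i,\lambda,y)\mapsto(t_i,\lambda f_i,\lambda\partial_tf_i)$. Its partial derivatives in $\lambda$ and $y$ at $(t_i^0,1,y^0)$ are the rows of \eqref{eq-bordered}. So it is an immersion, and it is injective near this point. Both vectors in the claim are near the same nonzero vector, so $\partial_tf_i(t_i,y')=\lambda\,\partial_tf_i(t_i,y)$ with $\lambda$ near $1$. Since $f_i$ vanishes at both points, $(t_i,1,y')$ and $(t_i,\lambda,y)$ have the same image.
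\end{proof}

Let $\cD\subset\cV$ be the branch locus of $\phi$.

\begin{claim}\label{cla-monodromy}
The monodromy group of $\phi$ over $\cV\setminus\cD$ is the symmetric group on the $\mu$ sheets.
\end{claim}

\begin{proof}
Let $t$ be a general point of a component of $\cD$. Near each ramification point over $t$ there are coordinates in which $\phi$ is $(z_1,z_2,\ldots)\mapsto(z_1^\nu,z_2,\ldots)$. By Claim~\ref{cla-reduced} we have $\nu=2$. At such a point $(t,y)$, the image of $d\phi$ is the tangent hyperplane to $\cD$ at $t$.

The image of $d\phi$ can also be read from the equations. It consists of the vectors $(v_1,\ldots,v_s)$ for which $(\partial_tf_i\cdot v_i)_{i\le s}$ lies in the column space of $D$. So it is the hyperplane
\[
\sum_{i=1}^s\xi_i\,\partial_tf_i(t_i,y)\cdot v_i=0,
\]
where $\xi\neq0$ spans the left kernel of $D(t,y)$. If $(t,y')$ is another ramification point, it gives the same hyperplane. Comparing the coefficients of $v_i$ for an index with $\xi_i\ne0$, we get $y'=y$ from Claim~\ref{cla-separate}.

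Thus there is one ramification point over $t$, and a small loop around $\cD$ at $t$ acts as a transposition. As $\cV$ is simply connected, the conjugates of such loops generate the fundamental group of $\cV\setminus\cD$. The action is transitive because $\cU\setminus\phi^{-1}(\cD)$ is connected. A transitive group generated by transpositions is the full symmetric group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-split}]
Let $\cP\subset T\times Y^\mu$ be the set of all tuples $(t,y_1,\ldots,y_\mu)$ in which the $y_a$ are distinct simple solutions for $t$. It is locally closed and defined over $F$. It is \'etale over $T$, so it is smooth and its irreducible components are disjoint. Let $\Omega\subset\cP$ consist of the tuples with $(t,y_a)\in\cU$ for all $a$. These are the orderings of the fibers of $\cU$ over $\cV\setminus\cD$. By Claim~\ref{cla-monodromy}, $\Omega$ is connected, so it lies in one component $K$ of $\cP$.

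The point $w^*=(t^0,y^0,\ldots,y^0)$ is a limit of points of $\Omega$. Conversely, if the closure of a component of $\cP$ contains $w^*$, then that component has points arbitrarily near $w^*$, and so meets $\Omega$. Hence $\overline K$ is the only component of $\overline{\cP}$ through the $F$-point $w^*$. By (F2), $K$ is an $F$-variety.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Subspace evasive sets}\label{sec-evasive}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first treat an $m$-dimensional set in a space of dimension $2m$. Let $W$ be a smooth $F$-variety of dimension $m\ge1$. Let $y,g:W\to\C^m$ be regular maps defined over $F$, with $y$ \'etale, and put
\[
S_W=\{(y(x),g(x)):x\in W(F)\}\subset F^{2m}.
\]
Let $J$ be the $m\times m$ matrix of regular functions with $dg=J\,dy$. For $p\in W$ define
\[
g_p(x)=g(x)-g(p)-J(p)\big(y(x)-y(p)\big),\qquad B_p=\{x\in W:g_p(x)=0\}.
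\]
Thus $B_p$ is the part of $W$ that lies in the tangent flat at $p$.

\begin{thm}\label{thm-evasive}
Let $j$ be the maximum of $m-\dim_pB_p$ over $p\in W(F)$.
\begin{enumerate}
\item Some $m$-flat in $F^{2m}$ contains at least $2^j$ points of $S_W$.
\item If $j(j+1)<m$, then some $m$-flat in $F^{2m}$ contains infinitely many points of $S_W$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of part 1]
Take $p\in W(F)$ with $\dim_pB_p=m-j$. Choose $a_1,\ldots,a_j\in F^m$ one at a time, so that $a_i\cdot g_p$ does not vanish identically on any component through $p$ of the zero set of the earlier functions. This is possible because those components have dimension $m-i+1>\dim_pB_p$, and $F^m$ is not covered by finitely many proper complex subspaces. The components of $y-y(p)$ generate the maximal ideal at $p$. So in the same way we can choose $b_{j+1},\ldots,b_m\in F^m$ such that $p$ is an isolated zero of the $m$ functions
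\begin{equation}\label{eq-base}
a_i\cdot g_p\quad(i\le j),\qquad\quad b_i\cdot(y-y(p))\quad(i>j).
\end{equation}
The first $j$ of them have zero differential at $p$. By Lemma~\ref{lem-corank}, the multiplicity $\mu$ of $p$ is at least $2^j$.

Put $a_i=0$ for $i>j$, and consider the equations
\[
f_i\big((L_i,c_i),x\big)=a_i\cdot g(x)-L_i\cdot y(x)-c_i=0,\qquad(L_i,c_i)\in\C^{m+1}.
\]
They are non-degenerate everywhere, since the columns of \eqref{eq-bordered} that belong to $c_i$ and $L_i$ form an invertible triangular matrix. The system \eqref{eq-base} arises from a choice of parameters in $F$. Theorem~\ref{thm-split} now gives parameters in $F$ with $\mu$ simple solutions in $W(F)$. We may take these to have distinct values of $y$, because $y$ is injective near $p$. They give $\mu$ points of $S_W$ that satisfy $m$ affine equations. The linear parts of the equations are independent, since the system has a simple solution. So the equations define an $m$-flat.
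\end{proof}

Part 2 occupies the next three claims. Let $\Delta$ be the diagonal of $W\times W$, and let
\[
\cB=\{(p,x)\in W\times W:g_p(x)=0\}\supset\Delta .
\]
For $R\subset W\times W$ write $R_p=\{x:(p,x)\in R\}$. Let $\Gamma$ be the union of those irreducible components $R$ of $\cB$ that contain $\Delta$ and have $\dim R\ge2m-j$. The individual components need not be defined over $F$, but $\Gamma$ is.

\begin{claim}\label{cla-rank}
The set $\Gamma$ is non-empty, and $\rank\,(J(x)-J(p))\le j$ for all $(p,x)\in\Gamma$.
\end{claim}

\begin{proof}
For $p$ in a dense open subset of $W$, every component $R$ of $\cB$ through $(p,p)$ contains $\Delta$ and has $\dim R_p=\dim R-m$. By (F1) this open set contains a point $p\in W(F)$. As $\dim_pB_p\ge m-j$, some such $R$ has dimension at least $2m-j$.

Now let $(p,x)$ be any point of a component $R$ of $\Gamma$. Then $\dim_xB_p\ge\dim R-m\ge m-j$. The differential of $g_p$ at $x$ is $(J(x)-J(p))\,dy$, and it vanishes on the Zariski tangent space of $B_p$ at $x$.
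\end{proof}

Let $R$ be a component of $\Gamma$. Since $R$ is irreducible, the components of the geometric generic fiber of the first projection $R\to W$ all have dimension $\dim R-m$, and the Galois group of $\C(W)$ permutes them transitively. The diagonal gives a $\C(W)$-point of this fiber. It lies on one component, and therefore on all of them. So we can replace $W$ by a dense open subset defined over $F$, restrict $\Gamma$ to it, and assume the following.
\begin{quote}
$(*)$ For every component $R$ of $\Gamma$ and every $x\in W$, each irreducible component of $R_x$ has dimension $\dim R-m$ and contains $x$.
\end{quote}
For a closed set $E\subset W$, let $\Gamma(E)$ be the closure of $\bigcup_{x\in E}\Gamma_x$.

\begin{claim}\label{cla-contains}
If $E$ is closed and irreducible, then every irreducible component of $\Gamma(E)$ contains $E$.
\end{claim}

\begin{proof}
Every component of $\Gamma(E)$ is the closure of the second projection of an irreducible component $Q$ of $R\cap(E\times W)$, for some component $R$ of $\Gamma$. Put $r=\dim R-m$. Since $W\times W$ is smooth, $\dim Q\ge\dim E+r$. By $(*)$, the fibers of the first projection $Q\to E$ have dimension at most $r$. Hence this projection is dominant and its non-empty fibers have dimension exactly $r$. Such a fiber $Q_x$ contains a whole component of $R_x$, so it contains $x$. The second projection of $Q$ therefore contains a dense subset of $E$.
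\end{proof}

\begin{claim}\label{cla-chain}
Let $p\in W(F)$. There are an integer $1\le\ell\le j+1$ and an $F$-variety $E\subset W$ such that $\dim E\ge m-j+\ell-1$ and $\rank\,(J(x)-J(p))\le\ell j$ for all $x\in E$.
\end{claim}

\begin{proof}
Put $E_0=\{p\}$ and $E_{i+1}=\Gamma(E_i)$. These closed sets are increasing and defined over $F$. By Claim~\ref{cla-rank} and induction, $\rank\,(J(x)-J(p))\le ij$ on $E_i$. By Claim~\ref{cla-contains} and induction, every component of $E_i$ contains $p$.

We have $\dim E_1\ge m-j$. Let $\ell\ge1$ be the first index with $\dim E_{\ell+1}=\dim E_\ell$. Then $m\ge\dim E_\ell\ge m-j+\ell-1$, and so $\ell\le j+1$. Let $E$ be a component of $E_\ell$ of largest dimension. Each component of $\Gamma(E)$ contains $E$ and lies in $E_{\ell+1}$, so it equals $E$. Thus $\Gamma(E)=E$. Since $p\in E$, it follows that $E_i\subset E$ for all $i$. Hence $E=E_\ell$ is both irreducible and defined over $F$.
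\end{proof}

\begin{proof}[Proof of part 2 of Theorem~\ref{thm-evasive}]
Take $p$, $\ell$ and $E$ as in Claim~\ref{cla-chain}. We have $\dim E>\ell j$. This is clear if $j=0$, and for $j\ge1$,
\[
\dim E-\ell j\ \ge\ m-(j+1)-\ell(j-1)\ \ge\ m-j(j+1)\ >\ 0 .
\]
The map $g_p:E\to\C^m$ is defined over $F$, and its differential has rank at most $\ell j$. On a dense open subset of $E$, the variety is smooth and this rank is constant. There the fibers of $g_p$ are smooth and have positive dimension. Choose an $F$-point of this open set. By (F2), the component of the fiber through it is an $F$-variety, and by (F1) it has infinitely many $F$-points. As $y$ has finite fibers, they give infinitely many points of $S_W$. All of these lie in one translate of the tangent flat at $p$.
\end{proof}

The general case follows by slicing.

\begin{thm}\label{thm-general}
Let $1\le k<n$ and $m=\min(k,n-k)$. Let $W_0$ be an $F$-variety and let $\pi:W_0\to\C^n$ be a regular map over $F$ whose image has dimension at least $n-k$. Then some $k$-flat in $F^n$ contains at least $2^{\sqrt m-1/2}$ points of $\pi(W_0(F))$. If moreover $\pi(W_0)$ meets every $k$-flat defined over $F$ in dimension at most $e$, then some $k$-flat contains at least $2^{m-e}$ such points.
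\end{thm}

\begin{proof}
Put $d=n-k$. Choose a smooth $F$-point $w$ of $W_0$ at which $d\pi$ has rank at least $d$. After permuting coordinates, $\pi_1,\ldots,\pi_d$ have independent differentials at $w$. Complete them to a system of local coordinates at $w$ by regular functions defined over $F$. Set all of these local coordinates, except $\pi_1,\ldots,\pi_m$, equal to their values at $w$. The resulting set is smooth of dimension $m$ at $w$. By (F2), it contains a smooth $F$-variety $W$ of dimension $m$ on which $y=(\pi_1,\ldots,\pi_m)$ is \'etale. Let $g=(\pi_{d+1},\ldots,\pi_{d+m})$.

An $m$-flat in $F^{2m}$ imposes $m$ equations on the coordinates in $y$ and $g$. Together with the $d-m$ equations that fix the coordinates $m+1,\ldots,d$, they define a $k$-flat in $F^n$. So a lower bound for $S_W$ gives the same bound for $\pi(W_0(F))$.

Let $j$ be as in Theorem~\ref{thm-evasive}. If $j(j+1)<m$, part 2 gives infinitely many points in a flat. Otherwise $j>\sqrt m-1/2$, and part 1 gives the first assertion. For the second, let $p\in W(F)$. Then $\pi$ maps $B_p$, with finite fibers, into a $k$-flat defined over $F$. Hence $\dim B_p\le e$ and $j\ge m-e$.
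\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Graphs without $K_{s,t}$}\label{sec-graphs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For $Z\subset X\times Y$ and $x\in X$, let $Z_x=\{y:(x,y)\in Z\}$. An \emph{$s\times t$ grid} in $Z$ consists of distinct $x_1,\ldots,x_s\in X(F)$ and distinct $y_1,\ldots,y_t\in Y(F)$ with $(x_i,y_a)\in Z$ for all $i$ and $a$.

\subsection{General hypersurfaces}

\begin{thm}\label{thm-grid}
Let $s\ge2$ and $0\le e\le s-2$. Let $X,Y$ be $F$-varieties of dimension at most $s$, and let $Z\subset X\times Y$ be an $F$-variety of dimension at least $2s-1$. Suppose that $\dim(Z_{x_1}\cap\cdots\cap Z_{x_s})\le e$ for all distinct $x_1,\ldots,x_s\in X(F)$. Then $Z$ contains an $s\times2^{s-2-e}$ grid.
\end{thm}

The plan is to find $s$ neighborhoods that pass through one point and are almost all tangent to a common subspace of codimension two, and then to apply Theorem~\ref{thm-split}. We first dispose of the degenerate cases, in which the grids are arbitrarily large.

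\begin{claim}\label{cla-product}
Let $A\subset X$ and $B\subset Y$ be $F$-varieties of positive dimension. If $Z\cap(A\times B)$ is dense in $A\times B$, then $Z$ contains $s\times t$ grids for every $t$.
\end{claim}

\begin{proof}
The tuples of distinct points with all pairs in $Z$ contain a dense open subset of the $F$-variety $A^s\times B^t$. Apply (F1).
\end{proof}

Replace $X$ and $Y$ by the closures, in $X$ and $Y$, of the projections of $Z$. Both have dimension at least $s-1$. By Claim~\ref{cla-product} we may assume that $Z$ is not dense in $X\times Y$. Then $\dim X=\dim Y=s$ and $\dim Z=2s-1$. The hypothesis of the theorem survives when $X$, $Y$ and $Z$ are replaced by dense open subsets. So we may assume that $X$ and $Y$ are smooth and that $Z$ is the zero set of a regular function $f$ over $F$ on an open subset of $X\times Y$. By generic smoothness we may also assume that $\partial_xf$ and $\partial_yf$ vanish nowhere on $Z$. Finally, we may assume that the matrix \eqref{eq-bordered}, with $T=X$, has constant rank $s+1-\kappa$ on $Z$.

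At a point of $Z$, let $H_X$ and $H_Y$ be the kernels of $\partial_xf$ and $\partial_yf$. Both have dimension $s-1$. The mixed second derivative of $f$ is a bilinear form $\omega$ on $H_X\times H_Y$, and the rank of \eqref{eq-bordered} is $2+\rank\,\omega$. So the left and right kernels $N_X\subset H_X$ and $N_Y\subset H_Y$ of $\omega$ both have dimension $\kappa$. Consider the maps
\[
\gamma_Y(x,y)=(y,[\partial_yf])\in\P(T^*Y),\qquad\gamma_X(x,y)=(x,[\partial_xf])\in\P(T^*X)
\]
on $Z$. The kernels of their differentials are $N_X\oplus0$ and $0\oplus N_Y$, respectively. Fix a point $(x^0,y^0)\in Z(F)$.

\begin{claim}\label{cla-levi}
If $\kappa>0$, then $Z$ contains $s\times t$ grids for every $t$.
\end{claim}

\begin{proof}
The maps $\gamma_Y$ and $\gamma_X$ have constant rank, so their fibers are smooth of dimension $\kappa$. Let $A\times\{y^0\}$ and $\{x^0\}\times B$ be the components of their fibers through $(x^0,y^0)$. By (F2), $A$ and $B$ are $F$-varieties.

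Let $\theta$ be the $1$-form $\partial_yf\cdot dy$ on $Z$. Its kernel is $H_X\oplus H_Y$, and on this kernel
\[
d\theta\big((a,b),(a',b')\big)=\omega(a,b')-\omega(a',b).
\]
The radical of this form is $N_X\oplus N_Y$. This is the Cauchy characteristic distribution of $\theta$. It has constant rank, so it is integrable \cite[Chapter II]{BCGGG}.

Let $\Lambda\subset Z$ be a small piece of its leaf through $(x^0,y^0)$. Then $\dim\Lambda=2\kappa$, and $\Lambda$ contains the germs of $A\times\{y^0\}$ and $\{x^0\}\times B$. The projection $\Lambda\to X$ has constant rank $\kappa$. Its image is therefore a $\kappa$-dimensional manifold containing the germ of $A$, and so it is that germ. In the same way $\Lambda$ projects to the germ of $B$. Comparing dimensions, $\Lambda$ is a neighborhood of $(x^0,y^0)$ in $A\times B$. Now Claim~\ref{cla-product} applies.
\end{proof}

From now on $\kappa=0$, which means that $f$ is non-degenerate on $Z$. Let $X^0$ be the component through $x^0$ of the smooth set $\{x:(x,y^0)\in Z\}$. It is an $F$-variety of dimension $s-1$, and the map
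\[
\gamma:X^0\to\P(T^*_{y^0}Y)\cong\P^{s-1},\qquad\gamma(x)=[\partial_yf(x,y^0)],
\]
is \'etale. Choose a line defined over $F$ through $\gamma(x^0)$. Let $A\subset X^0$ be the component through $x^0$ of its preimage. By (F2), $A$ is an $F$-variety of dimension one.

\begin{claim}\label{cla-choose}
There are distinct $x_1,\ldots,x_{s-e}\in A(F)$ and $x_{s-e+1},\ldots,x_s\in X^0(F)$ such that $y^0$ is an isolated point of $Z_{x_1}\cap\cdots\cap Z_{x_s}$.
\end{claim}

\begin{proof}
We choose the points in order, so that every component through $y^0$ of $Z_{x_1}\cap\cdots\cap Z_{x_i}$ has dimension $s-i$. Suppose that $i<s$ points have been chosen, and let $Q$ be one of these components (for $i=0$ take $Q=Y$). The set
\[
X_Q=\{x\in X^0:\{x\}\times Q\subset\overline Z\}
\]
is closed in $X^0$. If $x\in X_Q$, then $Z_x$ contains a neighborhood of $y^0$ in $Q$, because $Z$ is open in $\overline Z$. If $x\in X^0\setminus X_Q$, then $Z_x$ cuts the dimension of $Q$ at $y^0$ by one.

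If $i<s-e$, then $X_Q$ does not contain $A$. Otherwise any $s$ distinct $F$-points of $A$ would have a common neighborhood of dimension at least $s-i>e$. For every $i<s$, the set $X_Q$ is not all of $X^0$. Otherwise the nonzero Zariski tangent space of $Q$ at $y^0$ would be annihilated by every $\gamma(x)$, although the image of $\gamma$ is dense. There are finitely many components $Q$, so (F1) provides $x_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-grid}]
Consider the equations $f(x_i,y)=0$ for the points of Claim~\ref{cla-choose}. At $y^0$, the first $s-e$ rows of the matrix $D$ lie in a space of dimension two. So $D$ has rank at most $e+2$, and by Lemma~\ref{lem-corank} the multiplicity of $y^0$ is at least $2^{s-2-e}$. Apply Theorem~\ref{thm-split} with $T_i=X$ and $f_i=f$. The condition that the $s$ parameters be distinct is open and holds near $(x_1,\ldots,x_s)$. An $F$-point of $K$ that satisfies it gives the grid.
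\end{proof}

\subsection{The projective norm graph}

Let $F'$ be a field extension of $F$ of degree $s-1$. Choosing a basis of $F'$, we view $F'\times F^*$ as the set of $F$-points of $X=Y=\C^{s-1}\times\C^*$, and the norm as a polynomial over $F$. Put
\[
f\big((A,a),(B,b)\big)=\mathrm{Norm}(A+B)-ab .
\]

\begin{thm}\label{thm-norm}
The hypersurface $f=0$ contains an $s\times(s-1)!$ grid whose two sides are disjoint.
\end{thm}

\begin{proof}
The $s-1$ embeddings of $F'$ into $\C$ over $F$ give linear coordinates $A_l$ and $B_l$, in which $\mathrm{Norm}(A+B)=\prod_l(A_l+B_l)$. An element $\alpha\in F$ has all its coordinates equal to $\alpha$.

We first check non-degeneracy. Near any zero, $f$ is a unit times
\[
\sum_l\log(A_l+B_l)-\log a-\log b
\]
for suitable branches of the logarithm. In the matrix \eqref{eq-bordered} of this function, the row of $b$ has a single nonzero entry, in the first column. The column of $a$ has a single nonzero entry, in the first row. Deleting these two rows and two columns leaves the diagonal matrix with entries $-(A_l+B_l)^{-2}$. So the matrix is invertible.

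Choose distinct $\alpha_1,\ldots,\alpha_s\in F^*$, and let $x_i=(\alpha_i,\alpha_i^{s-1})$ and $y^0=(0,1)$. The function $f(x_i,\cdot)$ is the value at $z=\alpha_i$ of
\[
\prod_l(z+B_l)-bz^{s-1}=(1-b)z^{s-1}+\sigma_1(B)z^{s-2}+\cdots+\sigma_{s-1}(B),
\]
where $\sigma_r$ is the $r$-th elementary symmetric polynomial. A Vandermonde matrix is invertible, so these $s$ functions generate the ideal $(1-b,\sigma_1,\ldots,\sigma_{s-1})$. Its only zero is $y^0$. By Bezout's theorem for the homogeneous polynomials $\sigma_r$, the multiplicity is $(s-1)!$.

Now apply Theorem~\ref{thm-split}. Since $x_1,\ldots,x_s,y^0$ are distinct, we can choose an $F$-point of $K$ whose $s+(s-1)!$ entries are all distinct.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems~\ref{THM-main}--\ref{THM-norm}}\label{sec-transfer}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

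Each proof is by contradiction. If no constant $C$ works, then for every integer $\nu$ there is a counterexample with $C=\nu$ over some field $\F_{q_\nu}$. After passing to a subsequence, the bounded integer parameters, such as $n$, $k$, $e$ and the numbers of variables, do not depend on $\nu$. Let $F$ be a non-principal ultraproduct of the fields $\F_{q_\nu}$. By Theorem~\ref{thm-ax} we may regard $F$ as a pseudo-algebraically closed subfield of $\C$.

The polynomials in the counterexamples have bounded degree, so they define polynomials over $F$. By \L o\'s's theorem and Lemma~\ref{lem-dim}, upper bounds on the number of points in a flat, on the size of a grid, and on the dimension of an intersection all pass from the counterexamples to $F$. Lower bounds on size become lower bounds on dimension.

\begin{claim}\label{cla-size}
Let $S\subset F^N$ be the ultraproduct of sets $S_\nu\subset\F_{q_\nu}^N$ with $|S_\nu|/q_\nu^{d-1}\to\infty$. Then the Zariski closure of $S$ has dimension at least $d$.
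\end{claim}

\begin{proof}
The closure is defined by finitely many polynomials over $F$. Suppose that its dimension is less than $d$. By \L o\'s's theorem and Lemma~\ref{lem-dim}, for infinitely many $\nu$ the set $S_\nu$ lies in a variety of bounded complexity and dimension less than $d$. The same lemma then gives $|S_\nu|=O(q_\nu^{d-1})$ for these $\nu$.
\end{proof}

We also note that each irreducible component of the closure of a set of $F$-points is the closure of its own $F$-points. It is therefore an $F$-variety.

\begin{proof}[Proof of Theorems~\ref{THM-main} and~\ref{THM-finite}]
The ultraproduct of the sets $S_\nu$ has the form $S=\pi(\widetilde V(F))$, where $\widetilde V$ is a closed set defined over $F$ and $\pi$ is a coordinate projection. By Claim~\ref{cla-size}, the closure of $S$ has dimension at least $n-k$. So the closure of $\widetilde V(F)$ has a component $W_0$ whose image under $\pi$ has dimension at least $n-k$. This $W_0$ is an $F$-variety, and $\pi(W_0(F))\subset S$. Theorem~\ref{thm-general} gives a $k$-flat with at least $2^{\sqrt m-1/2}$ points of $S$, a contradiction.

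In the setting of Theorem~\ref{THM-finite}, the set $S$ lies in a closed set $V$ that meets every $k$-flat defined over $F$ in dimension at most $e$. Since $W_0(F)$ is dense in $W_0$, we have $\pi(W_0)\subset V$. The second assertion of Theorem~\ref{thm-general} now gives the contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM-graphs}]
We obtain $X$, $Y$ and $Z=Z_1\setminus Z_2$ over $F$, which satisfy the same bounds on dimensions and contain no $s\times2^{s-2-e}$ grid. By Claim~\ref{cla-size}, the closure of $Z(F)$ has a component of dimension at least $2s-1$. Removing $Z_2$ from this component leaves an $F$-variety $Z'\subset Z$ of the same dimension. The closures of its two projections are $F$-varieties of dimension at most $s$. Theorem~\ref{thm-grid} finds an $s\times2^{s-2-e}$ grid in $Z'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM-norm}]
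The ultraproduct $F'$ of the fields $\F_{q_\nu^{s-1}}$ is an extension of $F$ of degree $s-1$, and its norm is the ultraproduct of the norms. By Theorem~\ref{thm-norm} and \L o\'s's theorem, $\NG(q_\nu,s)$ contains $K_{s,(s-1)!}$ for infinitely many $\nu$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ultraproducts of finite fields}\label{sec-ultra}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a non-principal ultrafilter on the positive integers. The ultraproduct $F$ of fields $F_1,F_2,\ldots$ consists of the sequences $(a_\nu)$ with $a_\nu\in F_\nu$, where two sequences are identified if they agree on a set in the ultrafilter. \L o\'s's theorem says that a first-order statement about finitely many elements holds in $F$ if and only if the set of $\nu$ for which it holds in $F_\nu$ belongs to the ultrafilter. See \cite{FJ} for this and for the results below.

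\begin{thm}[Ax \cite{Ax68}]\label{thm-ax}
A non-principal ultraproduct of a sequence of finite fields whose characteristics tend to infinity is a pseudo-algebraically closed field of characteristic zero.
\end{thm}

This is a consequence of the Lang--Weil estimate \cite{LW54}. The ultraproduct has cardinality at most the continuum, so it embeds in $\C$.

\begin{lem}\label{lem-dim}
Fix $M$ and $d$, and consider two systems of at most $M$ polynomials of degree at most $M$ in at most $M$ variables. Let $V_1$ and $V_2$ be their zero sets over the algebraic closure.
\begin{enumerate}
\item The condition $\dim(V_1\setminus V_2)\le d$ is expressed by one quantifier-free formula in the coefficients, valid over every field.
\item If the coefficients lie in $\F_q$ and $\dim V_1\le d$, then $|V_1(\F_q)|\le C(M)\,q^d$.
\end{enumerate}
\end{lem}

The first part follows from quantifier elimination for algebraically closed fields, and the second from Bezout's inequality (see \cite{LW54,CDM92}).

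\end{document}
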